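\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Var}{Var}

\title{Optimal mixing rates for a class of mixing flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the mixing exponent of typical locally Hamiltonian flows with asymmetric logarithmic singularities. On a minimal component, correlations of $C^1$ observables are $O((\log t)^{-\sigma+\nu})$ for every $\nu>0$, where $\sigma=\min\{1,2-2\theta\}$ and $\theta$ is the second Kontsevich--Zorich exponent ($\theta=0$ in genus one). A single smooth observable shows that no larger exponent is possible.

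For a typical Arnol'd flow on $\T^2$ we find the exact order: correlations are $O(1/\log t)$, and no non-constant $C^1$ observable has self-correlation $o(1/\log t)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smooth area-preserving flows on surfaces}
Let $(\phi_t)$ be a smooth flow preserving an area form $\omega$ on a closed oriented surface $\M$, and let $W$ be its vector field. The form $\iota_W\omega$ is closed, so near each point the flow has a Hamiltonian. Such flows are called \emph{locally Hamiltonian}. We only consider flows whose fixed points are non-degenerate.

The surface splits into regions filled by periodic orbits and finitely many \emph{minimal components} (see \cite{Zor99}). On a minimal component $\M'$ the flow is a suspension over an interval exchange transformation (IET), under a roof with logarithmic singularities. A saddle loop delays the orbits on its two sides by different amounts, and in general this makes the singularities \emph{asymmetric} (Section \ref{sec:susp}). The simplest examples are the \emph{Arnol'd flows}: flows on $\T^2$ with a single saddle, which has a homoclinic loop.

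\subsection{Mixing and mixing rates}
Let $\mu$ be the normalized area on $\M'$, and put
\[
\Cor_t(f,g)=\int (f\circ\phi_t)\,g\,d\mu-\int f\,d\mu\int g\,d\mu .
\]
Mixing of typical Arnol'd flows is due to Sinai--Khanin \cite{SK}, and Kochergin \cite{Koc} removed their Diophantine condition. Ulcigrai \cite{Ulc07} and Ravotti \cite{Rav} proved mixing for typical flows with asymmetric singularities in every genus. With symmetric singularities the typical flow is not mixing \cite{Ulc11}.

The known upper bounds are small powers of $\log t$. For boxes in an Arnol'd flow, the argument of \cite{SK} gives $O((\log t)^{-\nu})$ for every $\nu<1/4$, as recorded in \cite{LL}. In any genus, Ravotti \cite{Rav} obtained the bound $C_{f,g}(\log t)^{-\nu}$, with an unspecified $\nu\in(0,1)$, for $C^1$ observables supported away from the fixed points. He left the optimal rate as an open question.

Lower bounds were proved by Lorenzo-Laguno \cite{LL}. For a typical flow, her main theorem provides times $t_m\to\infty$ and observables $f_m,g_m$ such that, for every $\nu>0$ and all large $m$,
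\begin{equation}\label{eq:LL}
|\Cor_{t_m}(f_m,g_m)|\ge\|f_m\|_{C^1}\|g_m\|_{C^1}(\log t_m)^{-2-\nu}.
\end{equation}
She also showed that, for a typical Arnol'd flow, the self-correlation of a box is at least $c/\log t$ along a sequence of times.

\subsection{Main results}
Let $\mathfrak g\ge1$ be the genus of $\M'$. If $\mathfrak g\geq2$, let $\theta\in(0,1)$ be the second Lyapunov exponent of the Kontsevich--Zorich cocycle on the corresponding stratum, the first being normalized to $1$. If $\mathfrak g=1$, let $\theta=0$. Set
\[
\sigma=\min\{1,\,2-2\theta\}.
\]
``Almost every'' refers to Katok's fundamental class (Section \ref{sec:typ}).

\begin{Main}\label{thm:A}
For almost every locally Hamiltonian flow with asymmetric logarithmic singularities on a minimal component $\M'$, the following holds.
\begin{itemize}
\item[(i)] For every $\nu>0$ there is $C$ such that, for all $f,g\in C^1(\M')$ and $t\ge3$,
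\[
|\Cor_t(f,g)|\le C\,\|f\|_{C^1}\|g\|_{C^1}(\log t)^{-\sigma+\nu}.
\]
If $\theta<1/2$, the last factor can be replaced by $(\log\log t)^2/\log t$.
\item[(ii)] There is a smooth function $f$, supported in the interior of $\M'$ and away from the fixed points, such that
\[
\limsup_{t\to\infty}\frac{\log|\Cor_t(f,f)|}{\log\log t}=-\sigma
\qquad\text{and}\qquad
\limsup_{t\to\infty}|\Cor_t(f,f)|\log t>0 .
\]
\end{itemize}
\end{Main}

Part (ii) replaces the exponent $2$ in \eqref{eq:LL} by $\sigma\le1$, and the sequences $f_m,g_m$ by one fixed function. Part (i) shows that $\sigma$ is optimal. It also gives a constant that is uniform in the observables, with no condition on their supports. The behaviour in (ii) is generic: for any $g\in C^1(\M')$ it holds for $g+sf$ with at most two exceptional values of $s$, because the self-correlation of $g+sf$ is quadratic in $s$.

Since the saddles are simple, the relevant stratum is the principal one, and $\sigma$ depends only on $\mathfrak g$. For $\mathfrak g=2$ one has $\theta=1/2$ \cite{Bai}, so $\sigma=1$ in genus one and two. For $\mathfrak g=3$ the numerical experiments of Kontsevich and Zorich (see \cite{KZ}) give $\theta\approx0.55$, hence $\sigma\approx0.9$. These values are not used in the proofs.

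For Arnol'd flows there is no loss in the upper bound, and the lower bound holds for every observable.

\begin{Main}\label{thm:B}
For almost every Arnol'd flow, the following holds.
\begin{itemize}
\item[(i)] There is $C$ such that $|\Cor_t(f,g)|\le C\|f\|_{C^1}\|g\|_{C^1}/\log t$ for all $f,g\in C^1(\M')$ and $t\ge3$. Correlations of indicator functions of boxes are also $O(1/\log t)$.
\item[(ii)] Every non-constant $f\in C^1(\M')$ satisfies $\limsup_{t\to\infty}|\Cor_t(f,f)|\log t>0$.
\end{itemize}
\end{Main}

In particular, the lower bound of \cite{LL} for boxes is sharp. Our results leave undetermined a factor $(\log t)^{o(1)}$ when $\theta\ge1/2$, and a factor $(\log\log t)^2$ in genus one with several saddles.

The exponent $\sigma$ arises as follows. At time $t$, a transversal arc of length $1/t$ is sheared along the flow by about $\log t$. This damps the part of an observable that oscillates on the time scale $L\le\log t$ by a factor $L/\log t$. That part has squared norm about $L^{2\theta-2}$, and the largest contribution comes from either $L=1$ or $L=\log t$. The two extremes require different lower bounds.

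Several ingredients come from earlier work. Integration by parts along sheared arcs goes back to Marcus \cite{Mar} and is used in \cite{FoU,Rav}; we turn it into an $L^2$ estimate and apply it scale by scale. The link between Lyapunov exponents and the local size of spectral measures is studied for translation flows in \cite{BS}. From \cite{LL} we take two ideas: a dominant Rokhlin tower on which the roof sums oscillate only logarithmically, and the alignment of the minima of convex roof sums at good rational approximations. In higher genus our construction aligns only some of the minima, and we control the others by a positivity argument.

\subsection{Organization of the paper}
Section \ref{sec:prelim} describes the suspension flow. Section \ref{sec:IET} introduces four conditions of full measure on the IET, and Section \ref{sec:BS} derives bounds on Birkhoff sums from them. The upper bounds are proved in Section \ref{sec:upper}. Sections \ref{sec:low} and \ref{sec:crit} give the lower bounds with exponents $2-2\theta$ and $1$, which complete Theorem \ref{thm:A}. Section \ref{sec:arnold} proves Theorem \ref{thm:B}(ii).

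\section{Preliminaries and reduction to suspension flows}\label{sec:prelim}

\subsection{Suspension flows}\label{sec:susp}
We may assume that every saddle connection is a loop homologous to zero, since this holds for almost every flow \cite[\S2]{Rav}. Choose a compact transversal arc $\Sigma$ in the interior of $\M'$ such that the backward orbit of each endpoint tends to a saddle without meeting the interior of $\Sigma$. The endpoints may coincide. For example, cut any transversal at its first two intersections with an outgoing separatrix.

Parametrize $\Sigma$ by $x\in[0,1]$ proportionally to $\iota_W\omega$, and let $\Phi(x,s)$ be the point reached from $x$ after time $s$. The first return map is an IET $T$ of $d\ge2$ intervals $I_1,\dots,I_d$, with length vector $\lambda$ and irreducible permutation $\pi$. The set $D$ of their $d-1$ interior endpoints consists exactly of the points that fall into a saddle before returning. ($T$ may be continuous at some of them.) Write $\|x\|=\operatorname{dist}(x,D)$.

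Let $\varphi$ be the return time and $\gamma=\inf\varphi>0$. After a linear change of time, $\int\varphi=1$ and $\Phi$ carries Lebesgue measure on $\{0\le s<\varphi(x)\}$ to $\mu$. A \emph{box} is a set $\Phi([x_1,x_2]\times[s_1,s_2])$ with $0\le s_1<s_2<\gamma$.

\begin{lemma}\label{lem:roof}
The roof $\varphi$ is smooth on $[0,1]\setminus D$. To the right (resp.\ left) of $a\in D$ it has the form $-\varphi_1(x)\log|x-a|+\varphi_2(x)$, where $\varphi_1,\varphi_2$ are smooth up to $a$ and $\varphi_1(a)=C_a^+>0$ (resp.\ $C_a^->0$). Orbit segments between consecutive returns have bounded length, and
\begin{equation}\label{eq:local}
\sup_{0\le s\le\varphi(x)}|\partial_x\Phi(x,s)|+\int_0^{\varphi(x)}|\partial_x\Phi(x,s)|\,ds\le \frac{C}{\|x\|}.
\end{equation}
\end{lemma}

\begin{proof}
By the isochore Morse lemma \cite{CV}, near a saddle there are coordinates in which the Hamiltonian is $uv$ and $\omega=\varrho(uv)\,du\wedge dv$, with $\varrho$ smooth and non-zero. Up to symmetries $\varrho>0$, and an orbit entering the square $|u|,|v|\le\eps$ on the level $uv=E$ is
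\[
s\mapsto\big(E\eps^{-1}e^{s/\varrho(E)},\ \eps e^{-s/\varrho(E)}\big),\qquad 0\le s\le\varrho(E)\log(\eps^2/|E|).
\]
Its derivative in $E$ is $O(e^{s/\varrho(E)})$, so both the supremum and the integral of this derivative are $O(1/|E|)$.

For $x$ near $a$, the orbit makes one or two such passages before returning, with $E$ a constant multiple of $x-a$. The rest of the trip takes a bounded time, smooth in $x$ on each side of $a$. This gives the form of $\varphi$ and the bound on the length. Each completed passage adds to $\partial_x\Phi$ a multiple $O(1/|E|)$ of $W$. The flow preserves this multiple, and $\int|W|\,ds$ is the length of the segment, so \eqref{eq:local} follows.
\end{proof}

Let $C^\pm=\sum_aC_a^\pm$. The singularities are \emph{asymmetric} if $C^+\ne C^-$, which we assume from now on. Put
\[
p_a^+(x)=\frac{\chi_{\{x>a\}}}{x-a},\qquad p_a^-(x)=\frac{\chi_{\{x<a\}}}{a-x},\qquad
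\Pi=\sum_{a\in D}(C_a^-p_a^--C_a^+p_a^+),\qquad \psi=\varphi'-\Pi .
\]
The function $\Pi$ is increasing on each $I_j$, and Lemma \ref{lem:roof} gives
\begin{equation}\label{eq:der}
|\psi|\le C\|x\|^{-1/2},\qquad \varphi''\ge c\|x\|^{-2}-C,\qquad |\varphi^{(j)}|\le C\|x\|^{-j}\quad(j=1,2,3).
\end{equation}

Write $S_nF=\sum_{k<n}F\circ T^k$ and $N(x,r)=\max\{n:S_n\varphi(x)\le r\}\le r/\gamma$. For $N=N(x,r)$ we have $\Phi(x,r)=\Phi(T^Nx,r-S_N\varphi(x))$. Differentiating and using \eqref{eq:local},
\begin{equation}\label{eq:shear}
\partial_x\Phi(x,r)=-S_N\varphi'(x)\,W+O\big(\|T^Nx\|^{-1}\big),\qquad
|\partial_x\Phi(x,r)|\le C\sum_{k\le N}\|T^kx\|^{-1}.
\end{equation}

For an Arnol'd flow, $d=2$, $T$ is a rotation by some $\alpha$, and $D=\{1-\alpha\}$. One of $C^\pm$ is twice the other.

\subsection{Measures and typicality}\label{sec:typ}
Katok's fundamental class is the pull-back of Lebesgue measure by the periods of $\iota_W\omega$ on the homology of $\M$ relative to the fixed points. Before normalization, the lengths of the $I_j$ are linearly independent periods of this kind. Hence a property that holds for almost every $\lambda$, for each irreducible $\pi$, holds for almost every flow; see \cite[\S\S2--3]{Rav}.

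\subsection{Notation}
We write $|E|$ for the Lebesgue measure of $E\subset[0,1]$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|_2$ for the scalar product and norm of $L^2(\mu)$. Observables are real, and $\|f\|_{C^1}=\sup_{\M'}(|f|+|df|)$. Set
\[
U_tf=f\circ\phi_t,\qquad A_L=\frac1L\int_0^LU_s\,ds .
\]
By Gronwall's inequality, $\|U_sf\|_{C^1}\le e^{\Lambda|s|}\|f\|_{C^1}$ for some $\Lambda>0$.

We fix $\kappa$ with $\max\{\theta,1/2\}<\kappa<1$. The letter $\eps$ denotes an arbitrarily small positive number. Constants $c,C>0$, and those implied by $O$, $\lesssim$ and $\asymp$, may depend on the flow and on $\eps$, and may change from line to line.

\section{IETs: background and typical properties}\label{sec:IET}

We use Rauzy--Veech induction as presented in \cite{Via}. Fix a loop $\mathfrak p$ in the Rauzy diagram that is strongly positive and neat in the sense of \cite[\S4]{AGY}. In particular its matrix $B_*$ has positive entries. Level $0$ of the induction is $T$ itself. Level $l+1$ is the first step at which a whole copy of $\mathfrak p$ has been traversed after level $l$.

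At level $l$ the induced IET acts on $I^{(l)}=\bigsqcup_i I_i^{(l)}$, with length vector $\lambda^{(l)}$. Let $\bar\lambda^{(l)}=\lambda^{(l)}/|I^{(l)}|$, a point of the unit simplex $\Delta$. The Rokhlin towers over the $I_i^{(l)}$ have heights $h_i^{(l)}$. Their floors partition $[0,1)$, and each floor lies in some $I_j$. For $k\le l$, let $B_{ij}^{(k,l)}$ be the number of floors of the $i$-th tower of level $l$ that lie in $I_j^{(k)}$. Then
\[
h^{(l)}=B^{(k,l)}h^{(k)},\qquad \lambda^{(k)}={}^tB^{(k,l)}\lambda^{(l)} .
\]
Each matrix $B_l=B^{(l,l+1)}$ is $B_*$ times a non-negative invertible matrix. This has three consequences.

First, all the heights $h_i^{(l)}$ are comparable to their maximum $h_l$. Hence $|I^{(l)}|\asymp1/h_l$. Also $\lambda_i^{(l)}\ge|I^{(l+1)}|$.

Second, the matrices ${}^tB_l$ contract the Hilbert metric uniformly. So the vectors $\bar\lambda^{(l)}$ that share a given path from level $l$ to level $l+j$ form a set of diameter $O(e^{-cj})$. Likewise the rows of $B^{(k,l)}$ are exponentially close in direction to $\lambda^{(k)}$, which gives
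\begin{equation}\label{eq:hilbert}
B^{(k,l)}_{ij}=h_i^{(l)}\lambda_j^{(k)}\big(1+O(e^{-c(l-k)})\big)\qquad(l>k).
\end{equation}

Third, given the path up to level $l$, the vector $\bar\lambda^{(l)}$ has density proportional to $(h^{(l)}\cdot\bar\lambda)^{-d}$ on $\Delta$. Its conditional law is therefore uniformly comparable to Lebesgue measure.

Let $\Omega_\pi$ be the antisymmetric matrix associated with $\pi$.

\begin{proposition}\label{prop:typ}
Almost every IET is minimal and has the following properties.
\begin{itemize}
\item[(H1)] There are $K_0,\Theta>0$ such that $\|B_l\|\lesssim(l+1)^{K_0}$ and $\log h_l\sim\Theta l$.
\item[(H2)] If $k\le l$ and $v\perp\lambda^{(k)}$, then $\|B^{(k,l)}v\|\lesssim e^{\theta\Theta(l-k)+\eps l}\|v\|$. If $\mathfrak g\ge2$, some $v\in\Omega_\pi\R^d$ with $v\perp\lambda$ satisfies $\log\|B^{(0,l)}v\|\sim\theta\Theta l$.
\item[(H3)] For infinitely many $l$, $\bar\lambda_1^{(l)}\ge1-l^{-1/d}$.
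\item[(H4)] Along some sequence of integers $h\to\infty$:
\begin{itemize}
\item[(a)] every orbit segment of length $h$ visits any interval $J$ at most $C(h|J|+1)$ times;
\item[(b)] there is an interval $J_0\subset(1/4,3/4)$ with $|J_0|\gtrsim1/h$ and $T^kJ_0\cap D=\emptyset$ for $0\le k<h$, on which $T^h$ is a translation by $\eta=o(1/(h\log h))$.
\end{itemize}
\end{itemize}
\end{proposition}

\begin{proof}
Minimality follows from Keane's theorem.

\emph{Conditions (H1) and (H2).} The map $\bar\lambda^{(l)}\mapsto\bar\lambda^{(l+1)}$, $l\ge1$, has full branches and bounded distortion. So it has an ergodic invariant probability equivalent to Lebesgue measure. The exponential tail estimate of Avila--Gou\"ezel--Yoccoz \cite[\S4]{AGY} shows that $\|B_1\|^{c}$ is integrable for some $c>0$. The Borel--Cantelli lemma and Oseledets' theorem now give (H1).

The non-zero exponents of the cocycle are proportional to the Kontsevich--Zorich exponents and are carried by the invariant subspace $\Omega_\pi\R^d$. The top exponent $\Theta$ is simple, and the vectors of slower growth form the hyperplane $\lambda^\perp$; see \cite{Zor97,Via}. The second exponent is positive if $\mathfrak g\ge2$ \cite{For}. Thus (H2) is Oseledets' theorem, with the usual subexponential control of its constants along the orbit.

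\emph{A recurrence statement.} Suppose that $E_l\subset\Delta$ contains the $l^{-2}$-neighbourhood in $\Delta$ of a set of measure $\gtrsim1/(l\log\log l)$. We claim that, almost surely, $\bar\lambda^{(l)}\in E_l$ infinitely often.

By contraction, $E_l$ contains a set $E_l'$ of measure $\gtrsim1/(l\log\log l)$ which is determined by the path over the next $\lceil C\log l\rceil$ levels. Let $l_{k+1}=l_k+\lceil C\log l_k\rceil$, so that $l_k\asymp k\log k$. The event $\bar\lambda^{(l_k)}\in E'_{l_k}$ is determined by the path up to level $l_{k+1}$. Its conditional probability, given the path up to level $l_k$, is $\gtrsim1/(k\log k\log\log k)$. This series diverges, and the claim follows.

\emph{Condition (H3).} The set $\{\bar\lambda_1\ge1-\frac12l^{-1/d}\}$ has measure $\asymp l^{-(d-1)/d}$, so the claim applies.

\emph{Condition (H4).} Take a rational point $\lambda^*$ in the interior of $\Delta$, and the permutation at the end of $\mathfrak p$. This IET has a periodic point $x_*$, of some period $p$, whose orbit avoids the endpoints of the exchanged intervals. For $\bar\lambda$ in a small ball around $\lambda^*$, the first $p$ iterates of $x_*$ keep their itinerary and stay at a fixed distance from these endpoints. Their total displacement is a linear form $\mathcal L(\bar\lambda)$ that vanishes at $\lambda^*$. Apply the claim to the part $E_l$ of the ball where $|\mathcal L|\le1/(l\log\log l)$.

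When $\bar\lambda^{(l)}\in E_l$, let $h\asymp h_l$ be the sum of the $p$ heights along this itinerary. All floors of level $l$ have length $\asymp1/h$, and an orbit segment of length $h$ passes through $O(1)$ towers. This gives (a). An interval of length $c/h$ around $|I^{(l)}|x_*$ has the properties in (b), except for its position, because $l\asymp\log h$. Since $|\eta|=o(1/h)$, the first $h$ images of its middle half have the same properties. By minimality one of them lies in $(1/4,3/4)$.
\end{proof}

From now on $T$ has the properties in Proposition \ref{prop:typ}.

\section{Bounds on the Birkhoff sums}\label{sec:BS}

\subsection{Deviation of ergodic averages}
The first two lemmas are versions of the deviation estimates of \cite{Zor97,For,FrU}. We prove them in the form that we need.

\begin{lemma}\label{lem:BV}
If $F$ has bounded variation on $[0,1]$, then $|S_nF(x)-n\int F|\lesssim n^{\theta+\eps}\Var F$ for all $x$ and $n\ge1$.
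\end{lemma}

\begin{proof}
Assume $\int F=0$ and $\Var F=1$. The sum of $F$ along the $i$-th tower of level $l$ oscillates by at most $1$ on $I_i^{(l)}$, since the floors are disjoint. Let $v_l\in\R^d$ be the vector of the mean values of these sums. Then $v_l\perp\lambda^{(l)}$, and $e_l=v_{l+1}-B_lv_l$ satisfies $e_l\perp\lambda^{(l+1)}$ and $\|e_l\|\lesssim\|B_l\|$. By (H1) and (H2),
\[
\|v_l\|\le\|B^{(0,l)}v_0\|+\sum_{k<l}\|B^{(k+1,l)}e_k\|\lesssim e^{(\theta\Theta+2\eps)l}.
\]
An orbit segment of length $n$ splits into complete passages through towers, with $O(\|B_l\|)$ passages at each level $l$ such that $h_l\lesssim n$. Summing over these levels gives the result.
\end{proof}

\begin{lemma}\label{lem:int}
Let $0<\rho<1/2$, $r\ge0$, $L\ge1$ and $\|f\|_{C^1}\le1$. If $\|T^kx\|\ge\rho$ for $k\le N(x,r+L)$, then
\begin{equation}\label{eq:int}
\Big|\int_r^{r+L}f(\Phi(x,s))\,ds-L\mu(f)\Big|\lesssim|\log\rho|\,(L^{\theta+\eps}+L\rho).
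\end{equation}
If $\|T^kx\|\ge\rho$ for $k<n$, then $|S_n\varphi(x)-n|\lesssim|\log\rho|\,(n^{\theta+\eps}+n\rho)$. Finally,
\begin{equation}\label{eq:AL}
\|A_L(f-\mu(f))\|_2\lesssim L^{\theta-1+\eps},
\end{equation}
and \eqref{eq:AL} also holds for the indicator function of a box.
\end{lemma}

\begin{proof}
Let $F(x)=\int_0^{\varphi(x)}f(\Phi(x,s))\,ds$. By \eqref{eq:local}, $|F'|\lesssim1/\|x\|$. So $F\chi_{\{\|x\|\ge\rho\}}$ has variation $O(|\log\rho|)$ and integral $\mu(f)+O(\rho|\log\rho|)$. Lemma \ref{lem:BV} with $f=1$ gives the bound on $S_n\varphi$.

For \eqref{eq:int}, subtract the mean from $f$ and apply Lemma \ref{lem:BV} to the at most $L/\gamma$ complete excursions between returns. The two incomplete ones last $O(|\log\rho|)$.

For \eqref{eq:AL}, take $\rho=L^{-5}/3$. The excluded points $x$ have measure $O(L^{-4})$. Since $\varphi\in L^2$, the part of $\M'$ above them has measure $O(L^{-2})$, and contributes $O(1/L)$ to the norm. For a box, $F$ is a step function and the same proof applies.
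\end{proof}

\subsection{Growth of the shear}
Asymptotics of the following kind are the basis of \cite{SK,Ulc07,Rav}. We need a small error term, valid for all $n$.

\begin{lemma}\label{lem:shear}
There is $K_1$ such that, with $\rho_n=n^{-1}\exp(K_1(\log\log n)^2)$, for all large $n$, all $a\in D$ and all $x$,
\[
S_np_a^\pm(x)=n\log n+O\big(n(\log\log n)^2\big)+S_n\big((p_a^\pm-\rho_n^{-1})_+\big)(x).
\]
\end{lemma}

\begin{proof}
We first show that every interval $J$ with $|J|\ge\rho_n$ satisfies
\begin{equation}\label{eq:small}
S_n\chi_J(x)=n|J|\big(1+O(1/\log n)\big).
\end{equation}
Let $k$ be the first level with $|I^{(k)}|\le|J|/\log n$, so that $k\lesssim\log n$. Let $l=k+\lceil C\log\log n\rceil$ with $C$ large. The interval $J$ lies between two unions of floors of level $k$ whose lengths differ by at most $2|J|/\log n$. By \eqref{eq:hilbert}, a complete passage through the $i$-th tower of level $l$ therefore visits $J$ exactly $h_i^{(l)}|J|(1+O(1/\log n))$ times.

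The two incomplete passages of our orbit segment cause an error $O(h_l|J|)$. By (H1),
\[
h_l\lesssim h_{k-1}\exp\big(C(\log\log n)^2\big)\lesssim |J|^{-1}\log n\,\exp\big(C(\log\log n)^2\big).
\]
This is at most $n/\log n$ if $K_1$ is large, which proves \eqref{eq:small}.

Now $\min\{p_a^\pm,\rho_n^{-1}\}=\int_0^{1/\rho_n}\chi_{\{p_a^\pm>u\}}\,du$, and these level sets are intervals of length at least $\rho_n$. The integral of this function over $[0,1]$ is $\log n+O((\log\log n)^2)$. The lemma follows from \eqref{eq:small}.
\end{proof}

For large $t$, let $n=\lfloor t\rfloor$ and
\[
\beta(t)=\frac1{\log t}+\Big|\Big\{x:|S_n\Pi(x)|<\tfrac12|C^+-C^-|\,n\log n\Big\}\Big| .
\]

\begin{corollary}\label{cor:beta}
We have $\beta(t)\lesssim(\log\log t)^2/\log t$. For an Arnol'd flow, $\beta(t)\lesssim1/\log t$.
\end{corollary}

\begin{proof}
Outside a set of measure $O(1/\log n)$, we have $\|T^kx\|\ge1/(n\log n)$ for all $k<n$. On the remaining set, the last term in Lemma \ref{lem:shear} has integral $O(n(\log\log n)^2)$. Markov's inequality gives the first bound.

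For an Arnol'd flow,
\[
\Pi(x)=-C^-\pi\cot\pi(x-a)-(C^+-C^-)p_a^+(x)+O(1).
\]
By Lemma \ref{lem:shear}, $S_np_a^+\ge(1-o(1))n\log n$ everywhere. So on the set defining $\beta$ we have $|\sum_{k<n}\cot\pi(x+k\alpha-a)|\gtrsim n\log n$. This sum is the conjugate function of a measure of mass $n$ on the circle. By Kolmogorov's weak-type inequality, it exceeds $u$ in modulus on a set of measure $O(n/u)$.
\end{proof}

\section{Proof of the upper bounds}\label{sec:upper}

\subsection{An $L^2$ shearing estimate}
For large $t$, put
\[
M=\lfloor t^{1/5}\rfloor,\qquad G_t=\{x:\|T^kx\|\ge t^{-2}\text{ for }0\le k\le3t/\gamma\}.
\]
The set $G_t$ is a union of $O(t)$ intervals, and its complement has measure $O(1/t)$. By Lemma \ref{lem:int},
\begin{equation}\label{eq:N}
N(x,r)=r+O(t^\kappa)\qquad(x\in G_t,\ 0\le r\le2t).
\end{equation}

\begin{lemma}\label{lem:avg}
For every bounded measurable $u$,
\begin{equation}\label{eq:avg}
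\mu(u)=\int_{G_t}\frac1M\int_0^Mu(\Phi(x,s))\,ds\,dx+O(t^{-c}\sup|u|).
\end{equation}
If $\|u\|_{C^1},\|g\|_{C^1}\le1$, then for every $x\in G_t$,
\begin{equation}\label{eq:CS}
\frac1M\int_0^M|u(\Phi(x,t+s))\,g(\Phi(x,s))|\,ds\le\|u\|_2\|g\|_2+O(t^{-c}).
\end{equation}
\end{lemma}

\begin{proof}
Since $T$ preserves Lebesgue measure, $M\mu(u)=\int_0^1\int_0^{S_M\varphi(x)}u(\Phi(x,s))\,ds\,dx$. On $G_t$ we have $S_M\varphi=M+O(M^\kappa)$. The integral of $S_M\varphi$ over the complement is $O(Mt^{-1/2})$, because $\varphi\in L^2$. This gives \eqref{eq:avg}. For \eqref{eq:CS}, use the Cauchy--Schwarz inequality and apply \eqref{eq:int} to $u^2$ and $g^2$.
\end{proof}

\begin{proposition}\label{prop:main}
There is $c_1>0$ such that, if $t$ is large and $u,Wu,g\in C^1(\M')$, then
\[
|\langle U_tWu,g\rangle|\lesssim\Big(\frac{\|u\|_2}{\log t}+\beta(t)\|Wu\|_2\Big)\|g\|_2+t^{-c_1}\big(\|u\|_{C^1}+\|Wu\|_{C^1}\big)\|g\|_{C^1}.
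\]
\end{proposition}

\begin{proof}
Normalize so that $\|u\|_{C^1}+\|Wu\|_{C^1}=\|g\|_{C^1}=1$. Let $n=\lfloor t\rfloor$ and $V=-S_n\Pi$. For $0\le s\le M$ write
\[
u_s(x)=u(\Phi(x,t+s)),\qquad \dot u_s(x)=(Wu)(\Phi(x,t+s)),\qquad g_s(x)=g(\Phi(x,s)).
\]
By \eqref{eq:avg}, it suffices to bound the average over $s$ of $\int_{G_t}\dot u_sg_s\,dx$.

Let $G'\subset G_t$ be the set where $|V|\ge\frac12|C^+-C^-|n\log n$. By \eqref{eq:CS}, the set $G_t\setminus G'$ contributes $O(\beta(t)\|Wu\|_2\|g\|_2+t^{-c})$. The function $V$ is monotone on each component of $G_t$. So $G'$ is a union of $O(t)$ intervals, on each of which $1/V$ has supremum and variation $O(1/(t\log t))$.

By \eqref{eq:shear} and \eqref{eq:N}, on $G_t$ we have
\[
u_s'=(V-S_n\psi)\,\dot u_s+O(R),\qquad |g_s'|\lesssim R,
\]
where $R(x)$ is the sum of $\|T^kx\|^{-1}$ over the indices with $k\le M/\gamma$ or $|k-n|\le Ct^\kappa$. Note that $\int_{G_t}R\lesssim t^\kappa\log t$. Hence
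\[
\int_{G'}\dot u_sg_s\,dx=\int_{G'}\frac{(u_sg_s)'}{V}\,dx+\int_{G'}\frac{S_n\psi}{V}\,\dot u_sg_s\,dx+O(t^{\kappa-1}).
\]
Average over $s$. Since $\int|S_n\psi|\lesssim n$, \eqref{eq:CS} bounds the second integral by $O(\|Wu\|_2\|g\|_2/\log t+t^{-c})$.

In the first integral, integrate by parts on each interval of $G'$. The boundary terms and $d(1/V)$ together form a signed measure on $G_t$ of total variation $O(1/\log t)$, which does not depend on $s$. We integrate $u_sg_s$ against this measure. By \eqref{eq:CS}, the average over $s$ is $O(\|u\|_2\|g\|_2/\log t+t^{-c})$.
\end{proof}

\subsection{Decomposition into scales}
\begin{proof}[Proof of Theorems \ref{thm:A}(i) and \ref{thm:B}(i)]
We may assume that $f,g$ have mean zero and that $t$ is large. Let $H_L=\frac12(1-U_L)A_L$. Since $A_{2L}=\frac12(1+U_L)A_L$, we have $A_L^*A_L-A_{2L}^*A_{2L}=H_L^*H_L$. Choose a power of two $L_*\asymp\log t$ with $e^{4\Lambda L_*}\le t^{c_1/4}$. Summing over the powers of two $1\le L<L_*$,
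\[
\langle U_tf,g\rangle=\langle U_t(1-A_1^*A_1)f,g\rangle+\sum_L\langle U_tH_Lf,H_Lg\rangle+\langle U_tA_{L_*}f,A_{L_*}g\rangle .
\]
We have $(1-A_1^*A_1)f=Wu_0$ and $H_Lf=Wu_L$, where
\[
u_0=-\int_{-1}^1(1-|s|)\int_0^sU_rf\,dr\,ds,\qquad u_L=-\frac L2A_L^2f .
\]
Apply Proposition \ref{prop:main} to these terms, and bound the $C^1$ norms by Gronwall's inequality. This gives
\begin{equation}\label{eq:sum}
\begin{aligned}
|\langle U_tf,g\rangle|\lesssim{}&\beta(t)\|f\|_2\|g\|_2+\sum_L\Big(\frac L{\log t}+\beta(t)\Big)\|A_Lf\|_2\|A_Lg\|_2\\
&+\|A_{L_*}f\|_2\|A_{L_*}g\|_2+t^{-c_1/2}\|f\|_{C^1}\|g\|_{C^1}.
\end{aligned}
\end{equation}
By \eqref{eq:AL}, the right side is at most a constant times
\[
\|f\|_{C^1}\|g\|_{C^1}\Big(\beta(t)+\frac1{\log t}\sum_LL^{2\theta-1+2\eps}+(\log t)^{2\theta-2+2\eps}\Big).
\]
If $\theta<1/2$ and $\eps$ is small, the bracket is $O(\beta(t))$. Otherwise it is $O(\beta(t)+(\log t)^{2\theta-2+2\eps})$. Corollary \ref{cor:beta} now gives the stated bounds for $C^1$ observables.

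For boxes, approximate the centred indicator functions by mean-zero functions of $C^1$ norm $O(t^{c_1/8})$, with $L^2$ error $O(t^{-c_1/16})$. Then use \eqref{eq:sum} and the last assertion of Lemma \ref{lem:int}.
\end{proof}

\section{The lower bound with exponent $2-2\theta$}\label{sec:low}

In this section $\mathfrak g\ge2$, so $\theta>0$. We find times $t$ at which $\phi_t$ moves most points by only $O(\log t)$ along their orbits, up to a tiny transversal error. An average $A_Lf$ with $L$ slightly larger than $\log t$ is then almost invariant under $\phi_t$.

\begin{proposition}\label{prop:low}
There is a smooth function $f$, supported in the interior of $\M'$ and away from the fixed points, such that $\limsup_{t\to\infty}(\log t)^{2-2\theta+\nu}|\Cor_t(f,f)|=\infty$ for every $\nu>0$.
\end{proposition}

\subsection{Construction of the test function}
\begin{lemma}\label{lem:test}
There is a smooth mean-zero function $f$ with such a support, and there are numbers $L_l$ with $\log L_l\sim\Theta l$, such that
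\[
\|A_Lf\|_\infty\lesssim L^{\theta-1+\eps}\quad(L\ge1),\qquad \|A_{L_l}f\|_2\ge L_l^{\theta-1-o(1)}.
\]
\end{lemma}

\begin{proof}
Close the first return segment of the midpoint of $I_j$ by an arc of $\Sigma$. The intersection matrix of these $d$ loops is $\pm\Omega_\pi$ (see \cite{Via}). Let $v\in\Omega_\pi\R^d$ be as in (H2). A linear combination $\Xi$ of closed forms Poincar\'e dual to the loops, and supported near them, has period $v_j$ on the $j$-th loop.

Put $f=\Xi(W)$ and $F=\sum_jv_j\chi_{I_j}$. The loops obtained from different interior points of $I_j$ are homotopic. So the integral of $f$ over an excursion differs from $F$ by a bounded coboundary, and $\mu(f)=v\cdot\lambda=0$. As excursions have bounded length,
\[
\int_0^rf(\Phi(x,s))\,ds=S_{N(x,r)}F(x)+O(1).
\]
Lemma \ref{lem:BV} gives the first bound.

At level $l$, choose $i$ so that $|(B^{(0,l)}v)_i|$ is maximal, and let $L=L_l=h_i^{(l)}$. On $I_i^{(l)}$ the sum $S_LF$ is a constant of modulus $L^{\theta+o(1)}$. Fix $0<\delta<1-\kappa$ and let $Y=\bigcup_{j<L^{1-\delta}}T^jI_i^{(l)}$. By (H1), $|Y|\ge L^{-\delta-o(1)}$.

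Shifting the starting point by $j<L^{1-\delta}$ iterates changes $S_LF$ by $O(L^{(1-\delta)(\theta+\eps)})$, by Lemma \ref{lem:BV}. For $x\in G_L$ and $0\le s<\gamma$, \eqref{eq:N} shows that replacing $S_LF(x)$ by $S_{N(x,L+s)}F(x)$ causes an error of the same size. If $\eps$ is small, these errors are negligible. Hence $|A_Lf(\Phi(x,s))|\ge L^{\theta-1-o(1)}$ for $x\in Y\cap G_L$ and $0\le s<\gamma$. Thus $\|A_Lf\|_2\ge L^{\theta-1-\delta/2-o(1)}$, and $\delta$ is arbitrarily small.
\end{proof}

\subsection{Choice of the times}
The next lemma follows \cite[\S6]{LL}, with a quantitative bound on the exceptional set.

\begin{lemma}\label{lem:tower}
For infinitely many $h$ there are $t\asymp h$, $\eta=O(1/h)$ and a set $E\subset[0,1]$ with $1-|E|\lesssim(\log h)^{-1/d}$, such that
\[
T^hx=x+\eta\quad\text{and}\quad 0\le t-S_h\varphi(x)\lesssim\log h\qquad(x\in E).
\]
\end{lemma}

\begin{proof}
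Take $l$ as in (H3), and let $h=h_1^{(l)}$ and $\delta=l^{-1/d}\asymp(\log h)^{-1/d}$. On $I_1^{(l)}$ the map $T^h$ is a translation by some $\eta$ with $|\eta|\le\delta|I^{(l)}|$. Let $J_1$ and $J_2$ be obtained from $I_1^{(l)}$ by removing a length $\delta|I^{(l)}|$ and $2\delta|I^{(l)}|$, respectively, at each end. Put $E=\bigcup_{j<h}T^jJ_2$. The heights are comparable, so $1-|E|\lesssim\delta$.

The floors are disjoint and have length $\asymp1/h$. Hence on $J_1$ we have $\sum_{k<h}\|T^kx\|^{-1}\lesssim h/\delta+h\log h\lesssim h\log h$, and so $|S_j\varphi'|\lesssim h\log h$ there for all $j\le h$. For $x\in J_2$ and $j<h$ we have $T^h(T^jx)=T^jx+\eta$ and
\begin{equation}\label{eq:cocycle}
S_h\varphi(T^jx)=S_h\varphi(x)+S_j\varphi(x+\eta)-S_j\varphi(x).
\end{equation}
So $S_h\varphi$ oscillates by $O(\log h)$ on $E$. Let $t=\sup_ES_h\varphi$. Then $t\asymp h$, since $S_h\varphi\ge\gamma h$ and $\int S_h\varphi=h$.
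\end{proof}

\subsection{Lower bound on the self-correlation}
\begin{proof}[Proof of Proposition \ref{prop:low}]
Fix a small $\nu>0$, and take $f$ from Lemma \ref{lem:test} and a large $h$ from Lemma \ref{lem:tower}. Since $\log L_l\sim\Theta l$, some $L=L_l$ satisfies
\[
(\log h)^{1+\nu}\le L\le(\log h)^{1+2\nu}.
\]
Let $g=A_Lf$, and let $E'$ be the set of $x\in E$ with $\|T^kx\|\ge h^{-1/2}$ for all $k\le3L/\gamma$.

Take $x\in E'$ and $0\le s<\varphi(x)$, and put $r=t-S_h\varphi(x)$. Both $s$ and $r$ are $O(\log h)$, and $\Phi(x,t+s)=\Phi(x+\eta,s+r)$. By \eqref{eq:shear}, the orbits of $x$ and $x+\eta$ stay within distance $O(h^{-1/3})$ up to time $3L$. Also $U_rg-g=\frac rL(U_L-1)A_rf$. By Lemma \ref{lem:test},
\[
|g(\Phi(x,t+s))-g(\Phi(x,s))|\lesssim h^{-1/3}+L^{-1}(\log h)^{\theta+\eps}.
\]
The part of $\M'$ above the complement of $E'$ has measure $O((\log h)^{-1/(2d)})$. Therefore
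\[
\|U_tg-g\|_2\lesssim h^{-1/3}+L^{-1}(\log h)^{\theta+\eps}+L^{\theta-1+\eps}(\log h)^{-1/(4d)}.
\]
Because $\theta>0$, this is $o(\|g\|_2)$ when $\eps$ is small in terms of $\nu$. Thus $\langle U_tg,g\rangle\ge\frac12\|g\|_2^2\geq L^{2\theta-2-o(1)}$.

Finally, $\langle U_tg,g\rangle$ is an average of $\Cor_{t'}(f,f)$ over $|t'-t|\le L$. So one such $t'$ satisfies $\Cor_{t'}(f,f)\ge(\log t')^{-(2-2\theta)(1+2\nu)-o(1)}$. As $\nu$ is arbitrary, the proposition follows.
\end{proof}

\section{The lower bound with exponent $1$}\label{sec:crit}

In this section the genus is arbitrary. Fix non-zero functions $w,b\in C_c^\infty((0,1))$ with $w\ge0$ and $\int b=0$. For $0<\tau<\gamma$, define a smooth mean-zero function on $\M'$ by
\[
f_\tau(\Phi(x,s))=w(x)\,b(s/\tau)\qquad(0\le s<\varphi(x)).
\]

\begin{proposition}\label{prop:crit}
For all sufficiently small $\tau$, $\limsup_{t\to\infty}\Cor_t(f_\tau,f_\tau)\log t>0$.
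\end{proposition}

For small $\tau$, the correlation is governed by the critical points of the sums $S_N\varphi$. All of them are minima, so their critical values enter through a \emph{positive} measure. Condition (H4) forces an atom in this measure, and the other critical points cannot cancel it.

\subsection{Convexity of the Birkhoff sums}
Let $h$ run through the sequence in (H4). A \emph{branch} is a pair $(N,J)$, where $\gamma h/2\le N\le3h/\gamma$ and $J$ is a component of $(0,1)\setminus\bigcup_{k<N}T^{-k}D$. On a branch we write $P=S_N\varphi$. By minimality the lengths of the branches tend to zero. If $J$ does not end at $0$ or $1$, then $P\to+\infty$ at both of its ends.

Put $m_N(x)=\min_{k<N}\|T^kx\|$, and let $m$ be the minimum of the $m_N$ over this range of $N$. Then
\begin{equation}\label{eq:m}
|\{m<r\}|\lesssim hr .
\end{equation}
By Lemma \ref{lem:BV}, applied to truncations of $\|x\|^{-2}$, the average $N^{-1}\sum_{k<N}\|T^kx\|^{-2}$ tends to infinity uniformly in $x$. So \eqref{eq:der} and (H4a) give, for large $h$,
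\begin{equation}\label{eq:convex}
P''\asymp\sum_{k<N}\|T^kx\|^{-2}\lesssim h^2+m_N^{-2},\qquad |P'''|\lesssim(P'')^{3/2}.
\end{equation}
By (H4a), the last term in Lemma \ref{lem:shear} is $O(m_N^{-1}+h(\log\log h)^2)$, and $S_N\psi=O(h+m_N^{-1/2})$. Hence
\[
P'=(C^--C^+)N\log N+O\big(h(\log\log h)^2+m_N^{-1}\big).
\]
So there is $C_1$ such that
\begin{equation}\label{eq:slope}
|P'(x)|\gtrsim h\log h\qquad\text{whenever }m_N(x)\ge\frac{C_1}{h\log h}.
\end{equation}

The last inequality in \eqref{eq:convex} is the self-concordance property of \cite{NN}. We use it as follows.

\begin{lemma}\label{lem:convex}
There is $r_0\in(0,\gamma/8)$ with the following property. Consider a branch that does not end at $0$ or $1$. Let $y$ be the minimum point of $P$ and $\ell=P''(y)^{-1/2}$.
\begin{itemize}
\item[(i)] On $\{P\le P(y)+2r_0\}$ there is a coordinate $z$ with $P=P(y)+z^2/2$ and $dx/dz=\ell(1+O(|z|))$. This set has length $\asymp\ell$.
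\item[(ii)] On $\{P\ge P(y)+r_0/2\}$ we have $P''\lesssim(P')^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:convex}, the function $\ell(x)=P''(x)^{-1/2}$ is Lipschitz, with a uniform constant $Q$. So $P''(x)=\ell^{-2}(1+O(|x-y|/\ell))$ for $|x-y|\le\ell/(2Q)$, and in particular this interval lies in $J$. Integrating, and using $dx/dz=z/P'$, gives (i) for small $r_0$.

For (ii), suppose first that $|x-y|\ge\ell(x)/(2Q)$. Integrating $P''$ over an interval of length $\ell(x)/(2Q)$ next to $x$ gives $|P'(x)|\gtrsim1/\ell(x)$. Otherwise, convexity gives $|P'(x)|\ge(P(x)-P(y))/|x-y|\ge Qr_0/\ell(x)$.
\end{proof}

\subsection{Choice of the times}
Let $J_0$ and $\eta$ be as in (H4b), and let $(h,J)$ be the branch containing $J_0$. Let $y_*$ be the minimum point of $P=S_h\varphi$ on $J$, and set
\[
t=t_h=S_h\varphi(y_*).
\]
Lemma \ref{lem:int}, applied to the midpoint of $J_0$, shows that $\gamma h\le t\le2h$. For rotations, the alignment in the next lemma appears in \cite[\S8]{LL}.

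\begin{lemma}\label{lem:align}
We have $m_h(y_*)\gtrsim1/(h\log h)$. For each $0\le j<h$, the function $S_h\varphi$ has a critical point $y_j$ such that $T^hy_j=y_j+\eta$ and, uniformly in $j$,
\[
|y_j-T^jy_*|\lesssim\frac1{h\log h},\qquad S_h\varphi(y_j)=t+o(1),\qquad S_h\varphi''(y_j)\lesssim(h\log h)^2 .
\]
\end{lemma}

\begin{proof}
Suppose that $y_*$ is in the right half of $J$; the other case is symmetric. For $k<h$, every point of $D$ to the left of $T^ky_*$ is then at distance $\gtrsim1/h$ from it. By (H4a), $S_hp_a^+(y_*)\lesssim h\log h$ for all $a$. Let $Z=\sum_{k<h}\|T^ky_*\|^{-1}$, so that $|S_h\psi(y_*)|\lesssim\sqrt{hZ}$. The equation $P'(y_*)=0$ gives $Z\lesssim h\log h+\sqrt{hZ}$. Hence $Z\lesssim h\log h$, which proves the first claim.

Let $J_1=\{x:|x-y_*|\le c/(h\log h)\}$ with $c$ small. For $x\in J_1$, both $x$ and $x+\eta$ lie in $J$, and their first $h$ iterates stay at least half as far from $D$ as those of $y_*$. By \eqref{eq:cocycle},
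\[
S_h\varphi(T^jx)=P(x)+O(|\eta|h\log h)=P(x)+o(1)\qquad(x\in J_1,\ j<h).
\]
By \eqref{eq:slope}, $m_h\lesssim1/(h\log h)$ on $J_1$. So $P''\gtrsim(h\log h)^2$ there, and $P$ exceeds $t$ by a fixed amount at the ends of $J_1$. Thus $S_h\varphi$ has a minimum $y_j$ in the interior of $T^jJ_1$, with value $t+o(1)$. If $y_j=T^jx$, then the first $h$ iterates of $y_j$ are among those of $x$ and $x+\eta$. So \eqref{eq:convex} gives $S_h\varphi''(y_j)\lesssim Z^2$.
\end{proof}

\subsection{Computation of the correlations}
\begin{proof}[Proof of Proposition \ref{prop:crit}]
Let $\mathsf k(u)=\int b(s)b(s-u)\,ds$. This function is even, has mean zero and is supported in $(-1,1)$. With $w_N=w\cdot(w\circ T^N)$,
\begin{equation}\label{eq:cor}
\Cor_t(f_\tau,f_\tau)=\tau\sum_N\int_0^1w_N(x)\,\mathsf k\Big(\frac{S_N\varphi(x)-t}{\tau}\Big)dx .
\end{equation}
Take $t=t_h$ and $\tau<r_0/2$. Implied constants below do not depend on $\tau$. For each $x$, at most one $N$ has $|S_N\varphi(x)-t|\le3r_0$.

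Terms with $N>3h/\gamma$ vanish. By Lemma \ref{lem:int}, terms with $N<\gamma h/2$ are supported in $\{m<h^{-2}\}$, so together they contribute $O(1/h)$ to the sum. For large $h$, the weight $w$ vanishes on the branches that end at $0$ or $1$. We sort the other branches by their minimum value $P(y)$. Those with $P(y)>t+r_0$ contribute nothing.

\emph{Branches with $P(y)<t-r_0$.} The function $\mathsf k(\cdot/\tau)$ has a primitive of size $O(\tau)$ supported in $[-\tau,\tau]$. Integration by parts bounds the integral over such a branch by
\[
C\tau\int_{J\cap\{|P-t|\le\tau\}}\Big(\frac{P''}{(P')^2}+\frac1{|P'|}\Big)dx .
\]
By Lemma \ref{lem:convex}(ii), $P''/(P')^2\lesssim1$ and $1/|P'|\lesssim h^{-1/2}$ on this set. Combining the first bound with \eqref{eq:convex} and \eqref{eq:slope}, and then using \eqref{eq:m}, the sum over all these branches is
\[
\lesssim\tau\int_0^1\min\Big\{1,\frac{h^2+m(x)^{-2}}{(h\log h)^2}\Big\}dx+\tau h^{-1/2}\lesssim\frac\tau{\log h}.
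\]

\emph{Branches with $|P(y)-t|\le r_0$.} Let $\mathsf K(u)=\int_\R\mathsf k(u+z^2/2)\,dz$. By Lemma \ref{lem:convex}(i), the integral over such a branch is
\[
\ell\Big(\sqrt\tau\,w_N(y)\,\mathsf K\Big(\frac{P(y)-t}\tau\Big)+O(\tau)\Big),
\]
because $\int|\mathsf k((u+z^2/2)/\tau)|\,|z|\,dz\lesssim\tau$ for every $u$. By \eqref{eq:convex} and \eqref{eq:slope}, $\ell\lesssim m_N(y)\lesssim1/(h\log h)$. The intervals in Lemma \ref{lem:convex}(i) are therefore contained in $\{m\le C/(h\log h)\}$, and they are pairwise disjoint. By \eqref{eq:m}, the sum of $\ell$ over these branches is $O(1/\log h)$.

Thus the positive measures
\[
\varpi_h=\log h\sum_{|P(y)-t|\le r_0}\ell\,w_N(y)\,\delta_{P(y)-t}
\]
on $[-r_0,r_0]$ have bounded mass and do not depend on $\tau$. For fixed $\tau$, as $h\to\infty$,
\begin{equation}\label{eq:final}
\tau^{-3/2}\,\Cor_{t_h}(f_\tau,f_\tau)\log h=\int\mathsf K(u/\tau)\,d\varpi_h(u)+O(\sqrt\tau)+o(1).
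\end{equation}

\emph{The atom.} By (H4a), each point occurs $O(1)$ times among the $y_j$ of Lemma \ref{lem:align}. These critical points therefore give $\varpi_h$ a mass at least
\[
\frac ch\sum_{j<h}\big(w(T^jy_*)^2-o(1)\big)=c\int w^2+o(1)
\]
at distance $o(1)$ from $0$. Pass to a subsequence along which $\varpi_h$ converges weakly to $\varpi$. Then $\varpi(\{0\})>0$.

The function $\mathsf K$ is continuous and tends to zero at $\pm\infty$. Moreover
\[
\mathsf K(0)=\frac1{\sqrt2}\int_\R\mathsf k(u)|u|^{-1/2}\,du=c\int_\R|\hat b(\xi)|^2|\xi|^{-1/2}\,d\xi>0 .
\]
By dominated convergence, $\int\mathsf K(u/\tau)\,d\varpi(u)\to\mathsf K(0)\varpi(\{0\})>0$ as $\tau\to0$. So for small $\tau$ the right side of \eqref{eq:final} has a positive lower limit along the subsequence. Since $t_h\asymp h$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
If $\theta\le1/2$, then $\sigma=1$, and we take $f=f_\tau$ from Proposition \ref{prop:crit}. If $\theta>1/2$, then $\sigma=2-2\theta<1$, and we take $f$ from Proposition \ref{prop:low}. In both cases the second upper limit in the theorem is positive, and the first is at least $-\sigma$. By part (i), the first is also at most $-\sigma$.
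\end{proof}

\section{Proof of Theorem \ref{thm:B}(ii)}\label{sec:arnold}

Now $T$ is the rotation by $\alpha$. Reversing the orientation of $\Sigma$ if necessary, we assume $C^+>C^-$. By Khinchin's theorem, almost every $\alpha$ has a sequence of denominators $q$ with $\eta=q\alpha-p=o(1/(q\log q))$, where $p$ is the nearest integer to $q\alpha$. Condition (H4) holds with $h=q$. Let $P=S_q\varphi$, and let $t=t_q$ be as in Section \ref{sec:crit}.

Let $f\in C^1(\M')$ have mean zero, and write $R(r)=\Cor_r(f,f)$. We first express $R$ near the time $t$ through its values at times $O(\log q)$.

\begin{lemma}\label{lem:renorm}
For fixed $s_0\in\R$, we have $R(t+s_0)=\int_0^1R(t+s_0-P(x))\,dx+O(q^{-c})$.
\end{lemma}

\begin{proof}
The Denjoy--Koksma inequality, applied to $\varphi\chi_{\{\|x\|\ge t^{-2}\}}$, gives $P=q+O(\log q)$ on $G_t$ and at $y_*$. So $r=t+s_0-P(x)$ is $O(\log q)$ for $x\in G_t$. By \eqref{eq:avg}, it suffices to show that
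\begin{equation}\label{eq:goal}
\frac1M\int_0^Mf(\Phi(T^qx,s+r))\,f(\Phi(x,s))\,ds=R(r)+O(q^{-c})
\end{equation}
for all $x\in G_t$ outside a set of measure $O(q^{-c})$.

Discard the points within $1/q$ of $0$ or $1$, and those with $\|T^kx\|<q^{-1/2}$ for some $k\le2M/\gamma$. For the remaining points $T^qx=x+\eta$. By \eqref{eq:shear}, replacing $x+\eta$ by $x$ for $s\ge|r|$ costs $O(|\eta|Mq^{1/2})$. So, up to $O(q^{-c})$, the left side of \eqref{eq:goal} is the average of $f_r=f\cdot U_{|r|}f$ along $\Phi(x,[0,M])$. Note that $\mu(f_r)=R(r)$.

Let $F_r(x')=\int_0^{\varphi(x')}f_r(\Phi(x',s))\,ds$. By \eqref{eq:shear},
\[
|F_r'(x')|\lesssim\varphi(x')\sum_{k\le C\log q}\|T^kx'\|^{-1}.
\]
Set $F_r$ equal to zero wherever one of these distances is less than $t^{-2}$. The resulting function has variation $O(\log^3q)$ and integral $R(r)+O(1/q)$, and it agrees with $F_r$ along our orbit segment. Since $N(x,M)=M+O(M^\kappa)$, Lemma \ref{lem:BV} gives \eqref{eq:goal}.
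\end{proof}

Define $\Psi(z)=(C^+-C^-)z-C^-\log z-\Psi_0$ for $z>0$, with the constant $\Psi_0$ chosen so that $\min\Psi=0$.

\begin{lemma}\label{lem:profile}
For every $s\in\R$, as $q\to\infty$,
\[
\big(R(t+s+1)-R(t+s)\big)\log q\longrightarrow\int_0^\infty\big(R(s+1-\Psi(z))-R(s-\Psi(z))\big)\,dz,
\]
where the integral converges as an improper integral.
\end{lemma}

\begin{proof}
Let $K(r)=\int_r^{r+1}R$. By Theorem \ref{thm:B}(i), $K$ tends to zero at $\pm\infty$. By Lemma \ref{lem:renorm}, we must find the limit of $\log q\int_0^1K'(t+s-P(x))\,dx$.

There are $q-1$ branches of $P$ that do not end at $0$ or $1$, each of length $(1+o(1))/q$. The points $y_j$ of Lemma \ref{lem:align} are distinct, because the points $T^jy_*$ are $1/(2q)$-separated. A branch contains at most one of them. So all but $O(1)$ branches have minimum value $t+o(1)$. The exceptional branches have total length $O(1/q)$ and can be ignored.

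On a branch with right end $e$, write $x=e-z/(q\log q)$. Fix a large $Z$ and let $1/Z\le z\le Z$. One of the first $q$ iterates of $x$ lies at distance $z/(q\log q)$ to the left of the singularity, and the others are at distance $\gtrsim1/q$ from it. Lemma \ref{lem:shear} gives
\[
P'(x)=q\log q\,\big(C^--C^++C^-/z+o(1)\big).
\]
By convexity the minimum of $P$ is attained in this range, and $P=t+\Psi(z)+o(1)$ there. Summed over the branches, these ranges contribute $\int_{1/Z}^ZK'(s-\Psi(z))\,dz$ in the limit.

The rest of a branch consists of two intervals. On each of them $P'$ is monotone, $|P'|\gtrsim q\log q$ with a constant independent of $Z$, and $P-t\ge Z':=\min\{\Psi(Z),\Psi(1/Z)\}-1$. By integration by parts, their total contribution is $O(\sup_{r\le s-Z'}|K(r)|)$. This tends to zero as $Z\to\infty$. The same estimate shows that the improper integral converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
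Suppose that $R(r)\log r\to0$. We show that $f=0$. The integral in Lemma \ref{lem:profile} then vanishes for every $s$. Write $R(r)=\int e^{i\xi r}d\varsigma(\xi)$, where $\varsigma$ is the spectral measure of $f$. It has no atoms, since $R\to0$.

A convergent improper integral equals its Abel limit. Hence, for every $s$,
\[
\lim_{\delta\to0^+}\int e^{i\xi s}(e^{i\xi}-1)\,\mathsf m_\delta(\xi)\,d\varsigma(\xi)=0,
\]
where
\[
\mathsf m_\delta(\xi)=\int_0^\infty e^{-\delta z-i\xi\Psi(z)}dz
=e^{i\xi\Psi_0}\,\Gamma(1+iC^-\xi)\,\big(\delta+i(C^+-C^-)\xi\big)^{-1-iC^-\xi}.
\]
Since $|\Gamma(1+iu)|^2=\pi u/\sinh\pi u$, we have $|\mathsf m_\delta(\xi)|\lesssim(1+|\xi|)^{1/2}/|\xi|$, uniformly in $\delta$. For $\xi\ne0$, $\mathsf m_\delta(\xi)$ has a non-zero limit $\mathsf m_0(\xi)$.

By dominated convergence, the finite measure $(e^{i\xi}-1)\mathsf m_0(\xi)\,d\varsigma(\xi)$ has zero Fourier transform. So $\varsigma$ is concentrated on $2\pi\Z$. As it has no atoms, $\varsigma=0$, and $f=0$.
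\end{proof}

\begin{thebibliography}{Ulc07}

\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006), 143--211.

\bibitem[Bai]{Bai} M. Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007), 1887--2073.

\bibitem[BS]{BS} A. I. Bufetov and B. Solomyak, \emph{A spectral cocycle for substitution systems and translation flows}, arXiv:1802.04783.

\bibitem[CV]{CV} Y. Colin de Verdi\`ere and J. Vey, \emph{Le lemme de Morse isochore}, Topology 18 (1979), 283--293.

\bibitem[For]{For} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem[FoU]{FoU} G. Forni and C. Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012), 251--273.

\bibitem[FrU]{FrU} K. Fr\k{a}czek and C. Ulcigrai, \emph{On the asymptotic growth of Birkhoff integrals for locally Hamiltonian flows and ergodicity of their extensions}, Comment. Math. Helv. 99 (2024), 231--354.

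\bibitem[Koc]{Koc} A. V. Kochergin, \emph{Non-degenerate fixed points and mixing in flows on a 2-torus. II}, Sb. Math. 195 (2004), 317--346.

\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, \emph{Lyapunov exponents and Hodge theory}, arXiv:hep-th/9701164.

\bibitem[LL]{LL} M. Lorenzo-Laguno, \emph{Lower bounds on mixing rates for a class of mixing flows on surfaces}, arXiv:2606.26197.

\bibitem[Mar]{Mar} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977), 81--105.

\bibitem[NN]{NN} Yu. Nesterov and A. Nemirovskii, \emph{Interior-point polynomial algorithms in convex programming}, SIAM, 1994.

\bibitem[Rav]{Rav} D. Ravotti, \emph{Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e 18 (2017), 3815--3861.

\bibitem[SK]{SK} Ya. G. Sinai and K. M. Khanin, \emph{Mixing for some classes of special flows over rotations of the circle}, Funct. Anal. Appl. 26 (1992), 155--169.

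\bibitem[Ulc07]{Ulc07} C. Ulcigrai, \emph{Mixing of asymmetric logarithmic suspension flows over interval exchange transformations}, Ergodic Theory Dynam. Systems 27 (2007), 991--1035.

\bibitem[Ulc11]{Ulc11} C. Ulcigrai, \emph{Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. 173 (2011), 1743--1778.

\bibitem[Via]{Via} M. Viana, \emph{Dynamics of interval exchange transformations and Teichm\"uller flows}, lecture notes, IMPA, 2008.

\bibitem[Zor97]{Zor97} A. Zorich, \emph{Deviation for interval exchange transformations}, Ergodic Theory Dynam. Systems 17 (1997), 1477--1499.

\bibitem[Zor99]{Zor99} A. Zorich, \emph{How do the leaves of a closed 1-form wind around a surface?}, in: Pseudoperiodic topology, Amer. Math. Soc. Transl. Ser. 2, 197 (1999), 135--178.

\end{thebibliography}

\end{document}
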